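\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\title[Rational points on globally $F$-regular varieties]{On rational points of globally $F$-regular varieties over function fields of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\Spec{\operatorname{Spec}}
\def\Hom{\operatorname{Hom}}
\def\Ext{\operatorname{Ext}}
\def\rank{\operatorname{rank}}
\def\sm{\operatorname{sm}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\bK}{\overline{K}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
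\theoremstyle{remark}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We prove that a geometrically globally $F$-regular projective variety over the function field of a curve over an algebraically closed field has a rational point, in every dimension and every positive characteristic. In particular, this holds for $F$-split smooth Fano varieties.
\end{abstract}

\maketitle

\section{Introduction}
The theorem of Graber--Harris--Starr \cite{GHS03} is a basic tool in the study of fibrations in characteristic zero. It implies that a family of varieties of Fano type over a curve has a section, and it settles one case of the problem of Lang and Manin on rational points over $C_1$ fields (see \cite[IV.6]{Kol96}, \cite{Esn03}, \cite{Esn23}). In positive characteristic, de Jong--Starr \cite{dJS03} proved that a section exists when the geometric generic fiber is normal and has a very free rational curve in its smooth locus. Rational connectedness alone is not enough. For a power $q\geq 3$ of the characteristic, the smooth surface $\sum_{i=0}^3t^ix_i^{q+1}=0$ over $k(t)$ is geometrically unirational \cite{SK79}, but a comparison of $t$-adic valuations shows that it has no rational point.

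The usual counterparts of varieties of Fano type in positive characteristic are the globally $F$-regular varieties \cite{SS10}. They are rationally chain connected by a recent theorem of Jovinelly--Lehmann--Riedl \cite{JLR26}, which followed work on threefolds in \cite{GLP15}. However, they need not be separably rationally connected (see Example \ref{example}), so neither this theorem nor \cite{dJS03} gives a section. For surfaces, the existence of rational points can be studied by classification (see \cite{CT11}, \cite{BT22}).

First, we state our main result, which puts no restriction on the dimension or on the characteristic.

\begin{thm}[Theorems \ref{main} and \ref{local}]\label{introA}
Let $k$ be an algebraically closed field of characteristic $p>0$ and let $K$ be either the function field of a curve over $k$ or $k((t))$. Let $X$ be a projective variety over $K$ such that $X_{\bK}$ is a globally $F$-regular variety. Then $X(K)\neq\emptyset$.
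\end{thm}

\begin{cor}[Corollaries \ref{fano} and \ref{section}]
Let $k$ and $K$ be as above.
\begin{enumerate}
\item Every geometrically $F$-split smooth Fano variety over $K$ has a rational point.
\item Every morphism $f\colon\sX\to B$ from a projective globally $F$-regular variety over $k$ to a smooth curve with $f_*\sO_{\sX}=\sO_B$ has a section.
\end{enumerate}
\end{cor}

We do not settle the problem for smooth Fano varieties that are not $F$-split. These can fail to be separably uniruled by an example of Waldron--Witaszek \cite{WW26}.

Next, we give the criterion that takes the place of \cite{dJS03}. It involves no rational curves, and it asks for positivity of the tangent bundle only on a finite cover, which may be inseparable. Here $L_{\min}$ is the minimal slope stabilized under Frobenius pullback (Definition \ref{slopes}).

\begin{thm}[Theorem \ref{criterion}]\label{introB}
Let $K$ be the function field of a curve over $k$ and $X$ be a geometrically integral projective variety of dimension $n$ over $K$. Let $C\subset X_{\sm}$ be a geometrically integral projective curve over $K$. Let $\psi\colon Y\to X_{\bK}$ be a finite surjective morphism of varieties and $u\colon\widetilde C\to Y_{\sm}$ be a morphism from a smooth projective curve with $\psi u(\widetilde C)=C_{\bK}$. Suppose that
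\[
L_{\min}(u^*T_Y)\geq a\quad\text{and}\quad L_{\min}(u^*\psi^*T_X)\geq -b
\]
for real numbers with $a>2nb\geq0$. Then $X(K)\neq\emptyset$.
\end{thm}

As in \cite{GHS03} and \cite{dJS03}, we attach vertical curves to a multisection, deform the union, and let it degenerate to a curve containing a section. In our situation the obstruction space need not vanish, however many curves are attached. We therefore only estimate dimensions. We place the union on a surface birational to $B\times\Gamma$, where $B$ is the base and $\Gamma$ is a constant curve. The members of its linear system that map to $X$ form a subset of more than half the dimension, and the closure of such a subset contains a divisor with a section as a reduced component.

Finally, we verify the hypothesis of the criterion by the following theorem.

\begin{thm}[Theorem \ref{cover}]\label{introC}
Let $X$ be a projective globally $F$-regular variety of positive dimension over an algebraically closed field and $H$ be a very ample divisor. Then $L_{\min}(T_X)\geq0$ with respect to $H$. Moreover, there is a finite purely inseparable morphism $\psi\colon Y\to X$ from a normal variety such that $L_{\min}(T_Y)>0$ with respect to $\psi^*H$.
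\end{thm}

The proof combines Ekedahl's quotients by foliations \cite{Eke87} with an argument of Mehta--Ramanathan \cite{MR83}. Rank one subsheaves of the cotangent bundle of a globally $F$-regular threefold were studied in \cite{Kaw21}, and free curves of higher genus on singular varieties were studied in \cite{JLR25}. Theorem \ref{introC} may overlap with the analysis of tangent sheaves in \cite{JLR26}, and we include a complete proof of the form that we need.

\begin{notation}
All fields have characteristic $p>0$, and $k$ is algebraically closed. A \textit{variety} over a field is an integral separated scheme of finite type, and $X_{\sm}$ is its smooth locus. We write $F$ for the absolute Frobenius morphism and $T_X$ for the dual of $\Omega_X$. The letter $B$ denotes a smooth projective curve over $k$, and $\bK$ denotes an algebraic closure of a field $K$. When we speak of slopes, pullbacks and tensor products are taken modulo torsion.
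\end{notation}

\section{Preliminaries}
This section collects the definitions and standard facts used below.

\begin{defn}
Let $X$ be a normal variety over an $F$-finite field. We call $X$ \emph{$F$-split} if $\sO_X\to F_*\sO_X$ splits. We call $X$ \emph{globally $F$-regular} if, for every effective divisor $D$, the map $\sO_X\to F^e_*\sO_X(D)$ splits for some $e>0$.
\end{defn}

\begin{lem}[{\cite[Theorem 3.9]{SS10}}]\label{SS}
Let $X$ be a normal variety over an $F$-finite field and $D$ be an effective divisor such that $X\setminus D$ is affine and strongly $F$-regular. If $\sO_X\to F^e_*\sO_X(D)$ splits for some $e>0$, then $X$ is globally $F$-regular.
\end{lem}

\begin{lem}[cf.~{\cite{GLP15}}]\label{geometric}
Let $X$ be a projective globally $F$-regular variety over an $F$-finite field $K$ with $H^0(X,\sO_X)=K$. Then $X_{\bK}$ is a globally $F$-regular variety.
\end{lem}
\begin{proof}
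Let $D$ be an effective Cartier divisor and take a splitting $F^e_*\sO_X(D)\to\sO_X$. We factor $F^e$ as the relative Frobenius morphism $X\to X'$ followed by the base change $w\colon X'\to X$ of $F^e_K$. Since $w^!\sO_X\simeq\sO_{X'}$, duality gives a map $(F^e_{X/K})_*\sO_X(D)\to\sO_{X'}$ sending $1$ to a nonzero element of the field $H^0(X',\sO_{X'})$. Hence $\sO_{X_{\bK}}\to F^e_*\sO_{X_{\bK}}(D_{\bK})$ splits.

In particular, $X_{\bK}$ is reduced, so we can choose $D$ ample with $X\setminus D$ smooth. Then $X_{\bK}$ is locally strongly $F$-regular by \cite[Theorem 3.3]{HH89}, and hence normal. It is also connected, and Lemma \ref{SS} applies.
\end{proof}

\begin{defn}\label{slopes}
Let $Z$ be a normal projective variety of dimension $n>0$ over $k$ with an ample divisor $H$. For a torsion-free sheaf $\sE\neq0$, we put
\[
\mu(\sE)\coloneqq\frac{c_1(\sE)\cdot H^{n-1}}{\rank(\sE)\,H^n},\qquad
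L_{\min}(\sE)\coloneqq\lim_{e\to\infty}\frac{\mu_{\min}(F^{e*}\sE)}{p^e}.
\]
Here $\mu_{\min}$ and $\mu_{\max}$ are the smallest and largest slopes in the Harder--Narasimhan filtration. The sequence defining $L_{\min}$ is non-increasing. On a smooth curve with no specified polarization, we take $H$ of degree one.
\end{defn}

For vector bundles on a smooth projective curve, pullback by a finite morphism multiplies $L_{\min}$ by the degree. We also have $L_{\min}(V\otimes V')\geq L_{\min}(V)+L_{\min}(V')$, since tensor products of nef bundles are nef \cite{Bar71}.

A \emph{foliation} on $Z$ is a saturated subsheaf $\sF\subset T_Z$ closed under Lie brackets and $p$-th powers. We allow $\sF=0$.

\begin{lem}[{\cite{Eke87}}]\label{ekedahl}
Let $\sF$ be a foliation on a normal variety $Z$ over $k$. Then $F$ factors as $Z\xrightarrow{\rho}Z/\sF\xrightarrow{\sigma}Z$, where $Z/\sF$ is normal, $\deg\sigma=p^{\rank(T_Z/\sF)}$, and
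\[
\rho^*(K_{Z/\sF}-\sigma^*K_Z)\sim(p-1)c_1(T_Z/\sF).
\]
\end{lem}

The last formula is the usual one, $K_Z-\rho^*K_{Z/\sF}\sim(p-1)c_1(\sF)$, combined with $\rho^*\sigma^*K_Z=pK_Z$. We give $Z/\sF$ the $k$-structure for which $\sigma$ is a $k$-morphism.

The next estimate allows the target to be arbitrarily singular at finitely many points of the curve. Because of this, multiple fibers will need no separate treatment.

\begin{lem}\label{deform}
Let $\sX\to B$ be a projective morphism. Let $\mathcal{D}\to P$ be a flat projective family of curves over a smooth variety, together with a morphism $\mathcal{D}\to B$. Let $M\to P$ be the scheme parametrizing $B$-morphisms from the fibers of $\mathcal{D}\to P$ to $\sX$. Suppose that $D$ is a reduced fiber and that a $B$-morphism $f\colon D\to\sX$ sends every generic point into the smooth locus of $\sX\to B$. Then $\dim_{[f]}M\geq\dim P+\chi(f)$, where
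\[
\chi(f)\coloneqq\dim\Hom(f^*\Omega_{\sX/B},\sO_D)-\dim\Ext^1(f^*\Omega_{\sX/B},\sO_D).
\]
\end{lem}
\begin{proof}
By \cite[III.2.2.4]{Ill71}, the groups $\Ext^i(Lf^*L_{\sX/B},\sO_D)$ for $i=0,1$ are a tangent space and an obstruction space for $M\to P$ at $[f]$. The sheaf $\mathcal{H}^{-1}(Lf^*L_{\sX/B})$ has finite support, so it has no nonzero map to $\sO_D$. The two groups are therefore $\Ext^i(f^*\Omega_{\sX/B},\sO_D)$. The complete local ring of $M$ is then a quotient of a power series ring over that of $P$, with $\dim\Hom$ variables and at most $\dim\Ext^1$ relations (cf.~\cite[I.2]{Kol96}).
\end{proof}

\section{Tangent sheaves of globally $F$-regular varieties}
In this section, we prove Theorem \ref{introC}. We begin with an approximate restriction theorem for $L_{\min}$. The estimate in Step 2 of its proof is modeled on \cite[Section 2]{Lan04}.

Given positive integers $m_1,\dots,m_{n-1}$, let $\kappa$ be the function field of the affine space $\prod_iH^0(\PP^n_k,\sO(m_i))$. The \emph{generic curve} of these degrees is the geometric generic complete intersection $\Lambda\subset\PP^n_{\overline{\kappa}}$. Let $\pi\colon Z\to\PP^n_k$ be a finite surjective morphism of varieties. Then $\pi^{-1}(\Lambda)$ is irreducible by \cite[Th\'eor\`eme 6.3]{Jou83}. It lies in no proper closed subset of $Z$ defined over $k$, and it misses every such subset of codimension at least two.

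\begin{prop}\label{restriction}
Let $\pi\colon Z\to\PP^n_k$ be a finite surjective morphism from a normal variety, $H\coloneqq\pi^*\sO(1)$, $\sE$ be a torsion-free sheaf, and $\varepsilon>0$. Then there is a generic curve $\Lambda$ such that
\[
L_{\min}(u^*\sE)\geq(L_{\min}(\sE)-\varepsilon)\deg u^*H
\]
for every non-constant morphism $u$ from a smooth projective curve to $\pi^{-1}(\Lambda)$. The same $\Lambda$ can be chosen for finitely many triples $(Z,\pi,\sE)$.
\end{prop}
\begin{proof}
Put $R\coloneqq\rank(\sE)\deg\pi$.

\textit{Step 1.} We show that there is a constant $c$ such that
\[
\mu_{\min}(\pi_*\sE')\geq\mu_{\min}(\sE')-c
\]
for every torsion-free sheaf $\sE'$ of the same rank as $\sE$. Let $\mathcal{A}\coloneqq\pi_*\sO_Z$ and choose $c'\geq 0$ such that $\mathcal{A}(c')$ is globally generated. Let $\sG'$ be the last step of the Harder--Narasimhan filtration of $\pi_*\sE'$ at which the slope drops by more than $c'$. If there is no such step, we put $\sG'=0$. The multiplication $\mathcal{A}\otimes\sG'\to\pi_*\sE'/\sG'$ vanishes, because $\Hom(\sG'(-c'),\pi_*\sE'/\sG')=0$. Thus $\pi_*\sE'/\sG'=\pi_*\mathcal{Q}$ for a torsion-free quotient $\mathcal{Q}$ of $\sE'$. Comparing Hilbert polynomials, we have $\mu(\pi_*\mathcal{Q})=\mu(\mathcal{Q})+\mu(\mathcal{A})$. By the choice of $\sG'$,
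\[
\mu_{\min}(\pi_*\sE')\geq\mu(\pi_*\mathcal{Q})-Rc'\geq\mu_{\min}(\sE')+\mu(\mathcal{A})-Rc'.
\]

\textit{Step 2.} Let $\Lambda$ be any generic curve, $\delta$ its degree, and $\Lambda_0$ its model over $\kappa$. We show that every vector bundle $V$ of rank $R$ on $\Lambda_0$ satisfies
\begin{equation}\label{instability}
L_{\min}(V)\geq\mu_{\min}(V)-R\delta.
\end{equation}
The universal complete intersection is the total space of the vector bundle $\bigoplus_i\mathcal{S}_i$ on $\PP^n_k$, where $\mathcal{S}_i$ is the kernel of $H^0(\sO(m_i))\otimes\sO\to\sO(m_i)$. The curve $\Lambda_0$ is a localization of it. Hence the sheaf $\mathcal{T}$ of $k$-derivations of $\Lambda_0$ is an extension of $T_{\PP^n}|_{\Lambda_0}$ by $\bigoplus_i\mathcal{S}_i|_{\Lambda_0}$. Both become globally generated after twisting by $\sO(1)$.

Suppose first that $V$ is semistable, and let $W$ be a nonzero proper step of the Harder--Narasimhan filtration of $F^*V$. By Cartier descent, $W$ is not preserved by the canonical connection. We obtain a nonzero map $W\otimes\mathcal{T}\to F^*V/W$, and hence a nonzero map $W(-1)\to F^*V/W$. Consecutive slopes of $F^*V$ therefore differ by at most $\delta$. Applying this to the Harder--Narasimhan factors of an arbitrary $V$, we get $\mu_{\min}(F^*V)\geq p\mu_{\min}(V)-R\delta$. Iteration gives \eqref{instability}. The same inequality holds on $\Lambda$, since Harder--Narasimhan filtrations commute with field extensions.

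\textit{Step 3.} Choose $e$ with $c+R\leq\varepsilon p^e$, and put $\sG\coloneqq\pi_*F^{e*}\sE$. A semistable sheaf on $\PP^n_k$ stays semistable on generic curves of suitable large degrees by \cite[Theorem 6.1]{MR82}, and the degrees can be chosen to work for finitely many sheaves at once. We may thus assume $\mu_{\min}(\sG|_\Lambda)=\delta\mu_{\min}(\sG)$. Since $F^{e*}u^*\sE$ is a quotient of $(\pi u)^*\sG$, Steps 1 and 2 give
\[
p^eL_{\min}(u^*\sE)\geq(\mu_{\min}(\sG)-R)\deg u^*H\geq(p^eL_{\min}(\sE)-c-R)\deg u^*H.\qedhere
\]
\end{proof}

\begin{cor}\label{tensor}
On a polarized normal projective variety, we have $L_{\min}(\sE\otimes\sE')\geq L_{\min}(\sE)+L_{\min}(\sE')$.
\end{cor}
\begin{proof}
After replacing $H$ by a multiple, we may assume $H=\pi^*\sO(1)$. We apply Proposition \ref{restriction} to $\sE$ and $\sE'$, and let $u$ be the normalization of $\pi^{-1}(\Lambda)_{\mathrm{red}}$. Every torsion-free quotient $\mathcal{Q}$ of $F^{e*}(\sE\otimes\sE')$ is locally free along this curve, and
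\[
\mu(\mathcal{Q})\deg u^*H=\mu(u^*\mathcal{Q})\geq p^e(L_{\min}(\sE)+L_{\min}(\sE')-2\varepsilon)\deg u^*H.
\]
Now let $\varepsilon\to0$.
\end{proof}

\begin{defn}
Let $X$ be a normal projective variety of dimension $n$ with an ample divisor $H$. A finite surjective purely inseparable morphism $\psi\colon Y\to X$ from a normal variety is a \emph{crepant cover} if $(K_Y-\psi^*K_X)\cdot(\psi^*H)^{n-1}=0$.
\end{defn}

\begin{lem}\label{crepant}
Let $X$ be an $F$-split normal projective variety over $k$ and $\psi\colon Y\to X$ be a finite surjective purely inseparable morphism from a normal variety.
\begin{enumerate}
\item The divisor $K_Y-\psi^*K_X$ is linearly equivalent to an effective divisor.
\item Suppose that $\psi$ is crepant, and let $s$ be a global section of a coherent sheaf $\sE$ on $Y$. If some $\sO_X$-linear map $\psi_*\sE\to\sO_X$ sends $s$ to $1$, then so does some $\sO_Y$-linear map $\sE\to\sO_Y$.
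\item If $\psi$ is crepant, then $Y$ is $F$-split.
\end{enumerate}
\end{lem}
\begin{proof}
We have $\sO_X\subset\psi_*\sO_Y\subset F^e_*\sO_X$ for some $e$, so there is a map $\tau\colon\psi_*\sO_Y\to\sO_X$ with $\tau(1)=1$. It is a nonzero section of the reflexive $\sO_Y$-module $\mathcal{H}om(\psi_*\sO_Y,\sO_X)\simeq\sO_Y(K_Y-\psi^*K_X)$. This proves (1).

If $\psi$ is crepant, then the divisor of $\tau$ is zero and $\tau$ generates this module. By duality, every map $\psi_*\sE\to\sO_X$ has the form $\tau\circ\psi_*\varphi$ with $\varphi\colon\sE\to\sO_Y$. Since $\varphi(s)$ is a constant, it equals $\tau(\varphi(s))$. This proves (2). For (3), we apply (2) to $\sE=F_*\sO_Y$ and the composite $F_*\psi_*\sO_Y\to F_*\sO_X\to\sO_X$.
\end{proof}

\begin{prop}\label{nef}
Let $X$ be an $F$-split normal projective variety of positive dimension over $k$ with an ample divisor $H$. Then $L_{\min}(T_X)\geq0$. If equality holds, then $X$ has a crepant cover of degree greater than one.
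\end{prop}
\begin{proof}
By Lemmas \ref{ekedahl} and \ref{crepant} (1), every foliation $\sF\neq T_X$ satisfies
\begin{equation}\label{normal}
\mu(T_X/\sF)\geq0,
\end{equation}
and $X/\sF\to X$ is crepant when equality holds.

We first show that Frobenius pullback preserves semistability on $X$. Otherwise, let $\sE$ be a counterexample of minimal rank. Let $W\subset F^*\sE$ be the maximal destabilizing subsheaf and $\mathcal{Q}$ be the quotient. By the minimality of the rank and Corollary \ref{tensor},
\[
L_{\min}(W\otimes\mathcal{Q}^{\vee})\geq\mu(W)-\mu_{\max}(\mathcal{Q})>0.
\]
Thus every nonzero subsheaf of $\mathcal{H}om(W,\mathcal{Q})$ has negative slope. Outside a subset of codimension two, the canonical connection $\nabla$ on $F^*\sE$ induces a map $T_X\to\mathcal{H}om(W,\mathcal{Q})$, which is nonzero by Cartier descent. Its kernel consists of the vector fields $v$ with $\nabla_vW\subset W$. This kernel is a foliation, because $\nabla$ is integrable and has zero $p$-curvature. This contradicts \eqref{normal}.

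It follows that $L_{\min}=\mu_{\min}$ on $X$. Let $\sF$ be the step of the Harder--Narasimhan filtration of $T_X$ made up of the factors of positive slope. If $\sF=T_X$, then $L_{\min}(T_X)>0$. Otherwise $\mu_{\max}(T_X/\sF)\leq0$. The map $\sF\otimes\sF\to T_X/\sF$ given by the bracket vanishes by Corollary \ref{tensor}. The map $F^*\sF\to T_X/\sF$ given by the $p$-th power vanishes as well. Hence $\sF$ is a foliation, and \eqref{normal} shows that $T_X/\sF$ is semistable of slope zero. In this case $L_{\min}(T_X)=0$, and $X/\sF\to X$ is the required cover.
\end{proof}

The following bound is of the same type as those obtained from the $F$-signature in \cite{CST18} and \cite{CR22}. We give a direct proof.

\begin{prop}\label{bounded}
Let $X$ be a projective globally $F$-regular variety over $k$ with a very ample divisor $H$. Then the degrees of the crepant covers of $X$ are bounded.
\end{prop}
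\begin{proof}
Take a finite surjective morphism $\pi\colon X\to\PP^n_k$ with $H=\pi^*\sO(1)$. Fix an embedding of $\sO_X$-modules $\mathcal{H}om(\pi_*\sO_X,\sO_{\PP^n})\subset\sO_X(cH)$. The sections of $\sO_X(cH)$ killed by all maps $F^e_*\sO_X(cH)\to\sO_X$ form a decreasing sequence of subspaces, and their intersection is zero by global $F$-regularity. Hence there is $e_0$ such that every nonzero section is sent to $1$ by some map $F^{e_0}_*\sO_X(cH)\to\sO_X$.

Let $\psi\colon Y\to X$ be a crepant cover and put $\mathcal{L}\coloneqq\psi^*\sO_X(H)$. We embed $(\pi\psi)_*\sO_Y$ into a direct sum of copies of $\sO(c')$ for some $c'$. For $e\gg0$, put $m\coloneqq p^e-c'-1$, and let $s$ be a nonzero section of $\mathcal{L}^m$. Some map $(\pi\psi)_*\mathcal{L}^m\to\sO(p^e-1)$ sends $s$ to a nonzero form. Some map $F^e_*\sO(p^e-1)\to\sO_{\PP^n}$ sends this form to $1$, because the monomials of degree $p^e-1$ are part of a basis of the polynomial ring over its $p^e$-th powers. By duality for $\pi$, we obtain a map
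\[
\psi_*F^e_*\mathcal{L}^m\to\sO_X(cH)
\]
that does not kill $s$. By the choice of $e_0$ and Lemma \ref{crepant} (2), there is a map $F^{e+e_0}_*\mathcal{L}^m\to\sO_Y$ sending $s$ to $1$.

Fix a smooth closed point $y\in Y$. We have shown that no nonzero global section of $\mathcal{L}^m$ lies in $\mathfrak{m}_y^{[p^{e+e_0}]}\mathcal{L}^m$. Therefore $h^0(Y,\mathcal{L}^m)\leq p^{n(e+e_0)}$. Letting $e\to\infty$, we get $\deg\psi\cdot H^n\leq n!\,p^{ne_0}$.
\end{proof}

\begin{thm}\label{cover}
Let $X$ be a projective globally $F$-regular variety of positive dimension over $k$ with a very ample divisor $H$. Then $L_{\min}(T_X)\geq0$, and there is a crepant cover $\psi\colon Y\to X$ with $L_{\min}(T_Y)>0$ with respect to $\psi^*H$.
\end{thm}
\begin{proof}
By Proposition \ref{bounded}, we can take a crepant cover $\psi$ of maximal degree. Then $Y$ is $F$-split by Lemma \ref{crepant} (3). It has no crepant cover of degree greater than one, since a composite of crepant covers is crepant. We conclude by applying Proposition \ref{nef} to $X$ and to $Y$.
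\end{proof}

\section{A criterion for the existence of rational points}
In this section, we prove Theorem \ref{introB}. We put $K\coloneqq k(B)$.

\begin{thm}\label{criterion}
Let $X$ be a geometrically integral projective variety of dimension $n$ over $K$ and $C\subset X_{\sm}$ be a geometrically integral projective curve over $K$. Let $\psi\colon Y\to X_{\bK}$ be a finite surjective morphism of varieties. Let $u\colon\widetilde C\to Y_{\sm}$ be a morphism from a smooth projective curve over $\bK$ with $\psi u(\widetilde C)=C_{\bK}$. Suppose that $L_{\min}(u^*T_Y)\geq a$ and $L_{\min}(u^*\psi^*T_X)\geq -b$ with $a>2nb\geq0$. Then $X(K)\neq\emptyset$.
\end{thm}

We keep these assumptions until the end of the section, and we begin by fixing some numbers. Let $g$ be the genus of $\widetilde C$ and $A$ be a very ample line bundle on $C$. Let $\Gamma$ be any smooth projective curve of genus $g$ over $k$, with a line bundle $A_\Gamma$ of degree $2g+1$. A general member of $|A\boxtimes A_\Gamma|$ on $C\times_K\Gamma_K$ is geometrically integral. Its arithmetic genus $g_1$ and its self-intersection number $d_1$ do not depend on $\Gamma$. Since $a>2nb$, we can fix $e$ so large that
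\[
r\coloneqq\lfloor p^ea\rfloor-2g\quad\text{and}\quad h\coloneqq n(\lceil p^eb\rceil+2g)
\]
satisfy
\begin{equation}\label{choice}
r/2>g+h+3(2g_1+d_1).
\end{equation}
We replace $u$ by its composite with the $\bK$-linear $e$-th Frobenius morphism, which does not change $g$. A vector bundle on $\widetilde C$ with $\mu_{\min}>2g-2$ has no $H^1$. Hence, for any $r$ points $\gamma_i$ of $\widetilde C$,
\begin{equation}\label{open}
H^1\bigl(u^*T_Y(-\textstyle\sum_{i=1}^r\gamma_i)\bigr)=0\quad\text{and}\quad h^1(u^*\psi^*T_X)\leq h.
\end{equation}

The first lemma provides the vertical curves. Their source is defined over $\overline{\FF}_p$.

\begin{lem}\label{teeth}
There are a smooth projective curve $\Gamma$ of genus $g$ over $\overline{\FF}_p$ and a nonempty open subset $O\subset(C_{\bK}\times\Gamma_{\bK})^r$ with the following property. For every $(x_i,\gamma_i)_i\in O(\bK)$, the points $\gamma_i$ are distinct, and there is a morphism $f\colon\Gamma_{\bK}\to(X_{\bK})_{\sm}$ with $f(\gamma_i)=x_i$ and
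\begin{equation}\label{excess}
\dim_{[f]}\Hom(\Gamma_{\bK},X_{\bK};\gamma_i\mapsto x_i)\leq\chi(f^*T_X)-nr+h.
\end{equation}
\end{lem}
\begin{proof}
We spread out $\widetilde C$ to a smooth projective family of curves $\mathcal{C}\to S$ over a variety $S$ over $\overline{\FF}_p$, so that $\widetilde C$ is the fiber over a $\bK$-point. Let $\mathcal{C}^{(r)}\to S_{\bK}$ be the variety of fibers with $r$ distinct marked points. Let $\mathcal{H}$ parametrize the morphisms from such marked curves to $Y_{\sm}\cap\psi^{-1}(X_{\sm})$ that satisfy the open conditions \eqref{open}. By the first condition, the evaluation map $\mathcal{H}\to\mathcal{C}^{(r)}\times Y^r$ is smooth, so its image is open.

The preimage of this open set in $\mathcal{C}^{(r)}\times\widetilde C^r$ under $\mathrm{id}\times u^r$ is nonempty, because $u$ itself satisfies \eqref{open}. Its image in $\mathcal{C}^{(r)}\times C_{\bK}^r$ therefore contains a dense open subset. Since $S(\overline{\FF}_p)$ is dense in $S_{\bK}$, this subset has a nonempty fiber $O$ over some point of $S(\overline{\FF}_p)$. Let $\Gamma$ be the corresponding curve. For each point of $O(\bK)$, we obtain a morphism $v\colon\Gamma_{\bK}\to Y$ in $\mathcal{H}$ such that $f\coloneqq\psi v$ sends $\gamma_i$ to $x_i$.

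It remains to prove \eqref{excess}. Let $\Phi$ be the scheme on its left-hand side. We embed a neighborhood of $[f]$ in $\Hom(\Gamma_{\bK},X_{\bK})$ into a smooth variety $N$ of dimension $h^0(f^*T_X)$. A small neighborhood $U$ of $[v]$ in $\Hom(\Gamma_{\bK},Y)$ maps to $N$ and is smooth over $Y_{\sm}^r$. As a set, the preimage of $\Phi$ in $U$ is the preimage of the finite set $\prod_i\psi^{-1}(x_i)$, so it has pure codimension $nr$. Since $N$ is smooth, taking preimages does not increase codimension. Thus every component of $\Phi$ through $[f]$ has codimension at least $nr$ in $N$. Finally, $h^0(f^*T_X)\leq\chi(f^*T_X)+h$.
\end{proof}

The second lemma provides a separable multisection to which these curves can be attached at all but boundedly many points of a fiber.

\begin{lem}\label{handle}
There are a finite \'etale $K$-scheme $\Delta$ of degree $d$ with $r\leq d\leq r+2g_1+d_1$, a $K$-morphism $x\colon\Delta\to C$, a closed immersion $y\colon\Delta\to\Gamma_K$, and points $\xi_1,\dots,\xi_r\in\Delta(\bK)$ such that $(x(\xi_i),y(\xi_i))_i\in O$.
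\end{lem}
\begin{proof}
Let $\Xi\in|A\boxtimes A_\Gamma|$ be a general member defined over $K$, with projections $x\colon\Xi\to C$ and $y_0\colon\Xi\to\Gamma_K$. Both are finite. Since $\Gamma$ is defined over a finite field, $\Gamma_K$ has a Frobenius endomorphism $\phi$ over $K$. Put $y_j\coloneqq\phi^j\circ y_0$.

We claim that the image of $(x,y_j)^r\colon\Xi^r_{\bK}\to(C_{\bK}\times\Gamma_{\bK})^r$ meets $O$ for $j\gg0$. Choose an ample line bundle $\mathcal{N}$ on $C_{\bK}\times\Gamma_{\bK}$ and a nonzero element $s\in H^0(\mathcal{N})^{\otimes r}$ vanishing outside $O$. The curves contained in members of $|\mathcal{N}|$ have bounded degrees over the two factors. Since $\deg y_j/\deg x\to\infty$, the image of $(x,y_j)$ is not such a curve for $j\gg0$. Then $(x,y_j)^*$ is injective on $H^0(\mathcal{N})$, and so is its $r$-th tensor power. The pullback of $s$ is nonzero, which proves the claim. We fix such a $j$ and put $y\coloneqq y_j$.

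Let $d$ be a multiple of $d_1$ with $r+2g_1\leq d\leq r+2g_1+d_1$, and let $\mathcal{L}$ be the power of $(A\boxtimes A_\Gamma)|_\Xi$ of degree $d$. Over $\bK$, the scheme
\[
I\coloneqq\{(\Delta,\xi_1,\dots,\xi_r)\in|\mathcal{L}|\times\Xi_{\sm}^r\mid\Delta\geq\textstyle\sum_i\xi_i\}
\]
is a projective bundle over $\Xi_{\sm}^r$ by Riemann--Roch, and $\dim I=\dim|\mathcal{L}|$. The map $I\to|\mathcal{L}|$ is quasi-finite, hence dominant. By the claim, a general $\Delta\in|\mathcal{L}|$ contains $r$ points giving a point of $O$.

Since $\mathcal{L}$ is very ample, a general $\Delta$ is geometrically reduced. Its geometric points have distinct images under $y$, because the pairs of distinct points in a fiber of $y$ form a family of dimension at most one and each pair imposes two conditions. As $K$ is infinite, we can choose such a $\Delta$ over $K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
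Let $\sX\to B$ be a flat projective model of $X$. We regard $\Gamma$ as a curve over $k$. Take $\Delta$, $x$, $y$, and $\xi_i$ as in Lemma \ref{handle}, and let $f$ be the corresponding morphism of Lemma \ref{teeth}. Put $\chi\coloneqq\chi(f^*T_X)$. Below, $m$ is a large integer and $O(1)$ denotes a quantity bounded independently of $m$.

\textit{Step 1. A nodal curve mapping to $\sX$.}
Let $\overline{D}_0\subset B\times\Gamma$ be the closure of $y(\Delta)$ and $D_0$ be its normalization, which may be disconnected. Then $D_0\to B$ is generically \'etale of degree $d$, and $x$ extends to a $B$-morphism $f_0\colon D_0\to\sX$.

We spread out $f$ and the $\xi_i$ over an open subset of a finite cover of $B$. By the upper semicontinuity of fiber dimension, infinitely many points $t\in B(k)$ have the following properties. The fiber $\{t\}\times\Gamma$ meets $\overline{D}_0$ transversally in $d$ points. There is a morphism $f_t$ from $\{t\}\times\Gamma$ to the smooth locus of $\sX_t$ that agrees with $f_0$ at $r$ chosen points among them and satisfies $\chi(f_t^*T_{\sX_t})=\chi$. The scheme of morphisms to $\sX_t$ with these $r$ values has dimension at most $\chi-nr+h$ at $[f_t]$.

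Choose distinct such points $t_1,\dots,t_m$. Let $\nu\colon\Sigma\to B\times\Gamma$ be a fixed resolution of the singular points of $\overline{D}_0$, followed by the blow-up of the $d-r$ intersection points that were not chosen in each of the $m$ fibers. The strict transform of $\overline{D}_0$ is $D_0$. Let $D_i$ be the strict transform of $\{t_i\}\times\Gamma$. Then
\[
D\coloneqq D_0+D_1+\dots+D_m\subset\Sigma
\]
is a curve whose singularities are $rm$ nodes. The morphisms $f_0$ and $f_{t_i}$ glue to a $B$-morphism $f_D\colon D\to\sX$.

\textit{Step 2. The dimension of $|D|$.}
Put $\overline{D}\coloneqq\nu_*D$. The pushforward of $\sO(\overline{D}_0)$ to $B$ has rank at least $d+1-g$. Riemann--Roch on $B$ gives $h^0(\sO(\overline{D}))\geq m(d+1-g)-O(1)$. We have $\nu_*\sO(D)=\mathcal{I}\otimes\sO(\overline{D})$. Here $\mathcal{I}$ is the product of a fixed ideal of finite colength and the squares of the maximal ideals of the $m(d-r)$ additional centers. Thus $\nu_*$ identifies $P\coloneqq|D|$ with a linear subspace of $|\overline{D}|$, and
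\begin{equation}\label{dimP}
\dim P\geq m\bigl(d+1-g-3(d-r)\bigr)-O(1).
\end{equation}

\textit{Step 3. The members that map to $\sX$.}
Let $\mathcal{D}\to P$ be the universal divisor and $M\to P$ be as in Lemma \ref{deform}. The sheaf $f_D^*\Omega_{\sX/B}$ is locally free of rank $n$ at the nodes. The normalization sequence of $D$ therefore gives $\chi(f_D)=\chi(f_0)+m(\chi-nr)$, and so
\[
\dim_{[f_D]}M\geq\dim P+m(\chi-nr)-O(1).
\]
The fiber of $M\to P$ through $[f_D]$ is $\Hom_B(D,\sX)$. By considering its restriction map to $\Hom_B(D_0,\sX)$ and using Step 1, we get
\[
\dim_{[f_D]}\Hom_B(D,\sX)\leq m(\chi-nr+h)+O(1).
\]
Take a component of $M$ of maximal dimension through $[f_D]$, and let $V\subset P$ be the closure of its image. The two inequalities and \eqref{dimP} show that
\[
\dim V\geq m\bigl(d+1-g-3(d-r)-h\bigr)-O(1).
\]
Put $j\coloneqq\lfloor d/2\rfloor+1$. By \eqref{choice} and the bounds on $d$, the coefficient of $m$ is greater than $d/2+1\geq j$.

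\textit{Step 4. Degeneration.}
Fix distinct points $z_1,\dots,z_j\in\Gamma(k)$. The degree of $\overline{D}$ on $B\times\{z_i\}$ is $m+O(1)$. Hence the members of $|\overline{D}|$ containing all of these $j$ curves form a linear subspace of codimension at most $jm+O(1)$. For $m\gg0$, this subspace meets the projective variety $V$. Let $D'\in V$ be a point of the intersection. The divisor $\nu_*D'$ has degree $d<2j$ over $B$. Therefore some $B\times\{z_i\}$ occurs in it with multiplicity exactly one.

By the definition of $V$, there are a smooth pointed curve $(T,0)$ and a morphism $T\to V$ sending $0$ to $D'$ whose restriction to $T\setminus\{0\}$ lifts to $M$. The family $\mathcal{D}_T\to T$ then carries a $B$-morphism to $\sX$ outside its special fiber $D'$. Let $R$ be the local ring of $\mathcal{D}_T$ at the generic point of the strict transform of $B\times\{z_i\}$ in $D'$. It is a $K$-algebra. A uniformizer of $T$ at $0$ is a nonzerodivisor of $R$ by flatness, and the quotient by it is $K$ because the multiplicity is one. Thus $R$ is a discrete valuation ring with residue field $K$, and $X$ has a point over its fraction field. The valuative criterion of properness gives $X(K)\neq\emptyset$.
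\end{proof}

\section{Rational points on globally $F$-regular varieties}
In this section, we combine the results above and draw some consequences.

\begin{thm}\label{main}
Let $X$ be a projective variety over $K=k(B)$ such that $X_{\bK}$ is a globally $F$-regular variety. Then $X(K)\neq\emptyset$.
\end{thm}
\begin{proof}
We may assume $n\coloneqq\dim X>0$. Since $X$ is geometrically integral and $K$ is infinite, a general linear projection gives a finite and generically \'etale morphism $\pi\colon X\to\PP^n_K$. Put $H\coloneqq\pi^*\sO(1)$. We apply Theorem \ref{cover} over $\bK$ and obtain $\psi\colon Y\to X_{\bK}$ with $L_{\min}(T_{X_{\bK}})\geq0$ and $\alpha\coloneqq L_{\min}(T_Y)>0$. Choose $\varepsilon>0$ with $\alpha-\varepsilon>2n\varepsilon$. Let $\Lambda$ be a generic curve given by Proposition \ref{restriction} for both $T_{X_{\bK}}$ and $T_Y$.

Let $k'$ be an algebraic closure of the field generated over $k$ by the coefficients of the equations of $\Lambda$. Then $\Lambda$ is defined over $k'$, and the field $\overline{\kappa}$ is an algebraic closure of $k'(B)$. The sections of a projective model of $X$ over $B$ are parametrized by a scheme locally of finite type over $k$. If this scheme has a $k'$-point, then it has a $k$-point. It is therefore enough to find a point of $X$ over $k'(B)$.

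The curve $C\coloneqq\pi^{-1}(\Lambda)$ is defined over $k'(B)$. It is a geometrically irreducible complete intersection in the smooth locus, and it is generically \'etale over $\Lambda$. Hence it is geometrically integral. Let $u\colon\widetilde C\to Y_{\overline{\kappa}}$ be the normalization of $(\pi\psi)^{-1}(\Lambda)_{\mathrm{red}}$, whose image lies in the smooth locus. With $\delta\coloneqq\deg u^*\psi^*H$, we have
\[
L_{\min}(u^*T_Y)\geq(\alpha-\varepsilon)\delta\quad\text{and}\quad L_{\min}(u^*\psi^*T_X)\geq-\varepsilon\delta.
\]
Now Theorem \ref{criterion} applies.
\end{proof}

We pass to Laurent series by the approximation argument of Colliot-Th\'el\`ene \cite[Th\'eor\`eme 7.5]{CT11}.

\begin{thm}\label{local}
Let $X$ be a projective variety over $K=k((t))$ such that $X_{\bK}$ is a globally $F$-regular variety. Then $X(K)\neq\emptyset$.
\end{thm}
\begin{proof}
Choose an ample effective Cartier divisor $D$ on $X$ with $X\setminus D$ smooth. We spread out $(X,D)$ to a projective scheme $\sX$ with a closed subscheme over a finitely generated $k[t]$-subalgebra $A\subset k[[t]]$. For some $e$, the map $\sO_{X'}\to(F^e_{X/K})_*\sO_X(D)$ splits over $\bK$, where $X'$ is as in the proof of Lemma \ref{geometric}. The existence of a splitting is a linear condition, so it holds over the fraction field of $A$. A splitting then extends over $A[1/c]$ for some $c\neq0$. After shrinking further, the geometric fibers over $A[1/c]$ are normal varieties, and they are globally $F$-regular by Lemma \ref{SS}.

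Let $R$ be the henselization of $k[t]$ at $t=0$. By Greenberg's theorem \cite{Gre66}, for every $N$ there is a $k[t]$-homomorphism $A\to R$ congruent to the inclusion $A\subset k[[t]]$ modulo $t^N$. For $N\gg0$ it does not kill $c$, and its image lies in a finite extension of $k(t)$. By Theorem \ref{main} and properness, the base change of $\sX$ along it has an $R$-point. Thus $\sX\times_Ak[[t]]$ has a point modulo $t^N$ for all $N$. By \cite{Gre66} again, it has a $k[[t]]$-point.
\end{proof}

\begin{cor}\label{fano}
Let $K$ be $k(B)$ or $k((t))$, and let $X$ be a geometrically connected smooth Fano variety over $K$. If $X_{\bK}$ is $F$-split, then $X(K)\neq\emptyset$.
\end{cor}
\begin{proof}
By duality, a splitting of $X_{\bK}$ corresponds to a divisor $D\in|(1-p)K_{X_{\bK}}|$ and factors through $F_*\sO(D)$. Since $D$ is ample, $X_{\bK}$ is globally $F$-regular by Lemma \ref{SS}.
\end{proof}

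\begin{cor}\label{section}
Let $f\colon\sX\to B$ be a morphism from a projective globally $F$-regular variety over $k$ with $f_*\sO_{\sX}=\sO_B$. Then $f$ has a section. If $\sX$ is smooth, then every fiber of $f$ has a component of multiplicity one.
\end{cor}
\begin{proof}
The generic fiber $X$ is globally $F$-regular by localization, and $H^0(X,\sO_X)=k(B)$. Lemma \ref{geometric} and Theorem \ref{main} give a section. The last assertion holds because the section has intersection number one with each fiber.
\end{proof}

We end with an example showing that Theorem \ref{main} is not a consequence of \cite{dJS03}. It is a borderline case of Koll\'ar's inseparable covers \cite{Kol95}, and it also appears in \cite[Example 7.3]{JLR26}.

\begin{eg}\label{example}
Let $p$ be odd and $n\geq3$ with $n+1=p\ell$. Let $G$ be a general form of degree $n+1$ in $x_0,\dots,x_n$ over $K=k(B)$, and put
\[
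X\coloneqq\{z^p=G\}\subset\PP(1^{n+1},\ell).
\]
The coefficient of $(x_0\cdots x_n)^{p-1}$ in $G^{p-1}$ is nonzero. Hence
\[
z^{p-1}(z^p-G)^{p-1}\notin(x_0^p,\dots,x_n^p,z^p),
\]
and Fedder's criterion shows that $\sO\to F_*\sO(D)$ splits on $X_{\bK}$ for the ample divisor $D=\{z=0\}$. The singularities of $X_{\bK}$ are formally of the form $z^p=y_1^2+\dots+y_n^2$, so they are strongly $F$-regular. By Lemma \ref{SS}, $X_{\bK}$ is globally $F$-regular.

On the other hand, by \cite[V.5]{Kol96}, the pullback of $\omega_{\PP^n}(p\ell)\simeq\sO_{\PP^n}$ embeds into the sheaf of $(n-1)$-forms on a resolution of $X_{\bK}$. Therefore neither this resolution nor the smooth locus of $X_{\bK}$ contains a very free rational curve.
\end{eg}

\end{document}
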